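# Smoothed Polynomial Complexity of Inequality Constrained Stochastic Nonlinear Optimization via Random-Walk Homotopy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nonconvex problems with a stochastic objective and deterministic equality and inequality constraints, and ask how long it takes to reach a local minimizer. In the worst case there is no bound. We prove a polynomial bound when the objective carries a small random linear term. A sequential quadratic scheme then comes within distance $\epsilon$ of a strict local minimizer in $\mathrm{poly}+O(\log\log(1/\epsilon))$ iterations, using $\mathrm{poly}\cdot\epsilon^{-2}$ samples. Linear independence, strict complementarity and second-order sufficiency are not assumed. The subproblems are nonconvex, and are solvable in polynomial time when the number of constraints is fixed. The scheme follows a random walk of objectives that ends at the given one. The same device yields *exact* local minimizers in smoothed polynomial *time* for coordinatewise concave programs over a box, and for local search problems with a linear objective in binary features and polynomial neighborhoods. These include local max-cut on arbitrary graphs and pure equilibria of congestion games, which are PLS-complete.

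## 1 Introduction

We consider the problem

$$
\min_{x\in\mathbb R^d}\ f(x)=\mathbb E[F(x;\xi)]\qquad\text{s.t.}\quad c(x)=0,\quad g(x)\le 0,\tag{1}
$$

where $c:\mathbb R^d\to\mathbb R^m$ and $g:\mathbb R^d\to\mathbb R^r$ are deterministic, and $f$ is available through independent realizations $F(\cdot;\xi)$. No function is assumed convex. Constrained least squares and constrained maximum likelihood are standard examples.

Na, Anitescu and Kolar [22] designed an active-set stochastic sequential quadratic programming (StoSQP) method for (1), and proved that its KKT residuals vanish almost surely. They left open a non-asymptotic analysis and the local rate. The available theory of these two questions consists of two separate parts.

(a) *Global results* bound the work needed to make the KKT residual at most $\epsilon$ [9, 10, 25]. Under sample-wise smoothness, $O(\epsilon^{-2})$ iterations and $\tilde O(\epsilon^{-3})$ samples suffice [25]. The output may be a saddle point, or far from every solution.

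(b) *Local results* give the optimal $\epsilon^{-2}$ sample rate near a nondegenerate solution [11, 14, 18]. They are asymptotic, and do not say when the iterates get there.

One would like a single guarantee: after a polynomial amount of work, fast convergence to a local minimizer. This fails in the worst case. For $f(x)=\pm\gamma x$ on $[-1,1]$ with unit Gaussian gradient noise, locating the minimizer takes order $\gamma^{-2}$ samples, and $\gamma$ is arbitrary. Without noise, deterministic methods still need order $\epsilon^{-1/2}$ evaluations to find an $\epsilon$-KKT point on a square [20, 29]. For quadratic programs, finding an exact KKT point is CLS-complete [17] and approximating a local minimizer is NP-hard [1].

We show that the guarantee holds for typical problems, in the sense of smoothed analysis [26]. Let $f(x)=f_0(x)-a^Tx$. The functions $f_0,c,g$ are chosen adversarially, and the *tilt* $a$ is drawn once from a distribution of width $\sigma$. Below, poly denotes a polynomial in the problem size, the bounds on the data, $1/\sigma$ and $1/\delta$. With probability $1-\delta$, we obtain the following.

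- **General constraints (Theorem 1).** A StoSQP scheme reaches distance $\epsilon$ from a strict local minimizer in $\mathrm{poly}+O(\log\log(1/\epsilon))$ iterations and $\mathrm{poly}\cdot\epsilon^{-2}$ samples. The minimizer has quadratic growth, with modulus and radius at least $1/\mathrm{poly}$.
- **Vertex solutions (Theorem 2).** When the task is to choose among vertices, an exact local minimizer is found in poly *time*, with any number of constraints.

The main obstacle is adaptivity. A random tilt makes the *global* minimizer well conditioned. A local method, however, selects one of possibly exponentially many local solutions after seeing the tilt, and it may select a degenerate one. We let the algorithm generate a random walk of tilts that ends at $a$ at a random time, and track a solution along it. The walk is statistically close to a martingale, so the expected total decrease achieved by the algorithm is bounded by the range of the objective. A degenerate solution would yield an unusually large decrease at the next step. Degenerate times are therefore rare, and the final time looks like any other.

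**Related work.** StoSQP for equality constraints was introduced in [6]. Generic nondegeneracy under tilts is known in qualitative form [13, 27], without a complexity bound. Our Lemma 3 is a continuous version of the isolation lemma [4, 21]; related stability bounds for perturbed global minimizers appear in [28]. The closest algorithmic ideas that we know are the random-walk perturbations of Devroye, Lugosi and Neu [12], under which the global leader of an online problem changes rarely, and homotopies through random polynomial systems [5]. Quadratic models of the constraints, and the resulting local order $3/2$ for degenerate problems, follow Anitescu [3].

For combinatorial local search, approximate local optima are computable in polynomial time [23], whereas exact ones are PLS-complete [16, 24]. Smoothed bounds for local max-cut are polynomial on complete graphs [2]. On general graphs, the best bounds that we know are quasi-polynomial [8, 15]. For congestion games, a smoothed approximation scheme is given in [19]. Those works analyze local search on the fixed objective. Theorem 2 concerns a different algorithm and makes no claim about that dynamics.

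**Structure of the paper.** Section 2 presents the perturbation model and three lemmas. Section 3 treats Problem (1), and Section 4 treats vertex solutions. We conclude in Section 5. Proofs are in the Appendix.

**Notation.** We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $t_+=\max\{t,0\}$, applied entrywise. The total variation distance is $\mathrm{TV}$.

## 2 Preliminaries

We use the following condition on the tilt.

**Assumption 1.** There are $\sigma\in(0,1]$ and $\Upsilon\ge1$ such that $\mathbb E\|a\|\le\Upsilon$ and $\mathrm{TV}(a,a+w)\le\|w\|/\sigma$ for all $w\in\mathbb R^d$.

The shift condition holds for any Gaussian with covariance at least $\sigma^2I$, and for the uniform law on any cube of side $\sigma\sqrt d$. It can also hold without any artificial perturbation. In least squares with a fixed design $Z$ and Gaussian responses $y$ of variance $s^2$, the empirical objective has the tilt $a=Z^Ty/n$. One may then take $\sigma=\min\{1,s\sqrt{\lambda_{\min}(Z^TZ)}/n\}$.

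### 2.1 A random walk that ends at the given problem

Fix an integer $T\ge 1$ and a step $h>0$. Let $\tau$ be uniform on $\{1,\dots,T\}$, and let $u_1,u_2,\dots$ be uniform on $[-1,1]^d$. These variables and $a$ are mutually independent. Define

$$
b_t=h\sum_{i=t+1}^{\tau}u_i,\qquad a_t=a-b_t\qquad(0\le t\le\tau).\tag{2}
$$

Then $a_\tau=a$ and $a_t=a_{t-1}+hu_t$. The latter formula also defines $a_t$ for $t>\tau$. Adding $b_t^Tx$ to $f$ changes its tilt to $a_t$, so an algorithm can follow the walk without knowing $a$.

Let $\mathbb P^\circ$ be the law under which $a_0$, rather than $a$, has the prescribed distribution and is independent of $(\tau,u_1,u_2,\dots)$. Under $\mathbb P^\circ$, the sequence $(a_t)$ is a martingale independent of $\tau$. Under both laws, the samples $\xi$ are independent of these variables.

**Lemma 1.** Under Assumption 1, $\mathrm{TV}(\mathbb P,\mathbb P^\circ)\le h\sqrt{Td}/\sigma$.

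The next identity accounts for all the decrease achieved along a walk.

**Lemma 2.** Let $\phi_a(x)=\phi_0(x)-a^T\psi(x)$ with $\phi_0,\psi$ bounded. For any random points $x_t$ and integrable tilts $a_t$, the gains $G_t=\phi_{a_t}(x_{t-1})-\phi_{a_t}(x_t)$ satisfy

$$
\sum_{t=1}^{n}\mathbb E G_t=\mathbb E[\phi_{a_0}(x_0)-\phi_{a_n}(x_n)]-\sum_{t=1}^n\mathbb E[(a_t-a_{t-1})^T\psi(x_{t-1})].
$$

The last sum vanishes if $(a_t)$ is a martingale and $(x_t)$ is adapted.

*Proof of Lemmas 1 and 2.* See Appendix A.1.

### 2.2 The effect of one fresh tilt

A fresh tilt produces quadratic growth on any fixed compact set. If the expected gain is small, it also leaves the minimizer near the current point.

**Lemma 3.** Let $\phi$ be continuous on a compact set $B$, with $x\in B\subseteq\{y:\|y-x\|\le\rho\}$. For $u$ uniform on $[-1,1]^d$, put

$$
\phi^u(y)=\phi(y)-hu^Ty,\qquad V(u)=\phi^u(x)-\min_B\phi^u .
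$$

(a) For $\beta\in(0,1)$, with probability at least $1-\beta$, the minimizer $y^\star$ of $\phi^u$ on $B$ is unique and

$$
\phi^u(y)-\phi^u(y^\star)\ge\frac{\beta h}{4d^2\rho}\|y-y^\star\|^2\qquad\forall y\in B.
$$

(b) The probability that some minimizer lies farther than $\rho/2$ from $x$ is at most $2d\,\big(2\sqrt d\,\mathbb EV/(h\rho)\big)^{1/2}$.

*Proof.* See Appendix A.2.

## 3 A Random-Walk StoSQP Scheme

We write $F(x;\xi)=F_0(x;\xi)-a^Tx$ and $f_0=\mathbb E[F_0(\cdot;\xi)]$, where $F_0,c,g$ and the law of $\xi$ do not depend on $a$. We suppose that the feasible set $\Omega$ lies in $\mathcal X=\{x:\|x\|\le\Upsilon\}$. We use the $\ell_1$ merit function

$$
\phi_a(x)=f_0(x)-a^Tx+\Lambda v(x),\qquad v(x)=\|c(x)\|_1+\|g(x)_+\|_1 .
$$

Its model at $x$ is

$$
\mathcal M(y;x)=\bar\nabla f^T(y-x)+\tfrac12(y-x)^T\bar\nabla^2f\,(y-x)+\Lambda\big(\|c^x(y)\|_1+\|g^x(y)_+\|_1\big).
$$

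Here $c^x,g^x$ are the second-order Taylor polynomials of the constraints at $x$. The estimates $\bar\nabla f,\bar\nabla^2f$ are averages over fresh samples at $x$. The trust region is $B(x)=\{y\in\mathcal X:\|y-x\|\le\rho\}$.

### 3.1 The proposed scheme

The inputs are $x_0\in\mathcal X$, a failure probability $\delta\in(0,1)$, and an accuracy $\epsilon\in(0,\rho)$. The parameters $\Lambda,L,T,h,\rho,\mu,\omega$ are specified in (4) and do not depend on $\epsilon$.

**Step 1: Draw the walk.** Generate $\tau$ and $b_1,\dots,b_\tau$ as in (2).

**Step 2: Track a solution.** For $t=1,\dots,\tau-1$, build the model at $x_{t-1}$ from $\lceil\rho^{-4}\rceil$ gradient samples and $\lceil\rho^{-2}\rceil$ Hessian samples. Let $x_t\in B(x_{t-1})$ minimize $\mathcal M(y;x_{t-1})+b_t^Ty$ over $B(x_{t-1})$, up to an additive error $L\rho^3$.

**Step 3: Freeze the region and refine.** Set $z_0=x_{\tau-1}$ and $s_0=\rho$. While $s_k>\epsilon$, let

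$$
s_{k+1}=\max\Big\{\epsilon,\ \frac{s_k^{3/2}}{\sqrt\omega}\Big\},\qquad n_k=\frac{1920\,\Upsilon^2}{\mu^2\,\delta\,\epsilon\, s_{k+1}}.\tag{3}
$$

Build the model at $z_k$ from $\lceil n_k\rceil$ gradient samples and $\lceil s_k^2n_k\rceil$ Hessian samples. Let $z_{k+1}\in B(z_0)$ minimize $\mathcal M(y;z_k)$ over $B(z_0)$, up to an additive error $Ls_k^3$. Return the last iterate $z_N$.

The approximate minimizers are selected by any fixed measurable rule applied to the subproblem.

### 3.2 Assumptions and choice of parameters

**Assumption 2 (Regularity).** On $\mathcal X$, the Hessians of $f_0,c_i,g_i$ are $\Upsilon$-Lipschitz, and $|f_0|$, $\|\nabla f_0\|$ and $v$ are at most $\Upsilon$. The sampled gradients and Hessians are unbiased, with

$$
\mathbb E\|\nabla F_0-\nabla f_0\|^2\le\Upsilon^2,\qquad\mathbb E\|\nabla^2F_0-\nabla^2f_0\|_F^2\le\Upsilon^2 .
$$

**Assumption 3 (No infeasible stationary points).** For each $x\in\mathcal X\setminus\Omega$, there is $y\in\mathcal X\setminus\{x\}$ such that the directional derivative satisfies $v'(x;y-x)\le-\|y-x\|/\Upsilon$.

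Assumption 3 holds if the constraints linearized at $x$ have a solution $y\in\mathcal X$ with $\|y-x\|\le\Upsilon v(x)$. It plays the role of the condition on infeasible points in [22, Assumption 4]. It allows dependent and redundant constraints, and we use it only to show that the limit is feasible.

We set

$$
\begin{gathered}
\Lambda=\frac{7\Upsilon^2}{\delta},\qquad L=\Upsilon\big(1+\Lambda(m+r)\big),\qquad K=\frac{50\Lambda\Upsilon d}{(\delta\sigma)^2},\qquad\kappa=\frac{400d^3K}{\delta^2},\\
T=\lceil49L^2\kappa^6\rceil,\qquad h=\frac{\delta\sigma}{5\sqrt{Td}},\qquad\rho=\kappa h,\qquad\mu=\frac{\delta}{20d^2\kappa},\qquad\omega=\frac{\mu}{24L}.
\end{gathered}\tag{4}
$$

These numbers and their reciprocals are bounded by polynomials in $d,m,r,\Upsilon,1/\sigma,1/\delta$. Since $\rho\le\kappa/\sqrt T$ and $7\kappa\ge1920d^2/\delta$, we have

$$
\rho\le\frac1{7L\kappa^2}\le\frac\omega4\le\frac14.\tag{5}
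$$

### 3.3 Convergence analysis

We first show that Step 2 ends next to a well-conditioned local minimizer of the *given* problem.

**Lemma 4.** Under Assumptions 1–3, the following holds with probability at least $1-4\delta/5$. There is $x^\star\in\Omega$ with $\|x^\star-z_0\|\le\rho/2$ and

$$
\phi_a(y)\ge\phi_a(x^\star)+\mu\|y-x^\star\|^2\qquad\forall y\in B(z_0).\tag{6}
$$

*Proof.* See Appendix B.1.

Step 3 converges superlinearly to this point.

**Theorem 1 (Smoothed complexity).** Under Assumptions 1–3, for every $x_0\in\mathcal X$, the following statements hold with probability at least $1-\delta$ over the tilt, the samples and the walk.

(a) Problem (1) has a strict local minimizer $x^\star$ such that $f(y)\ge f(x^\star)+\mu\|y-x^\star\|^2$ for all $y\in\Omega$ with $\|y-x^\star\|\le\rho/2$.

(b) The iterates satisfy $\|z_k-x^\star\|\le s_k\le\max\{\epsilon,4^{-(3/2)^k}\}$. In particular, $\|z_N-x^\star\|\le\epsilon$.

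The scheme always stops within $T+\lceil\log_{3/2}\log_4(1/\epsilon)\rceil$ iterations.

*Proof.* See Appendix B.2.

### 3.4 Discussion on sample complexities

Step 2 uses at most $2T\lceil\rho^{-4}\rceil$ samples, whatever $\epsilon$ is. By (5), the radii $s_k$ at least halve at each iteration except possibly the last. Therefore

$$
\sum_{k<N}\frac{\epsilon}{s_{k+1}}\le3,\qquad\sum_{k<N}\frac{s_k^2}{s_{k+1}}\le\sum_{k<N}\sqrt{s_k}\le2.\tag{7}
$$

Together with (3), this gives the totals

$$
\text{gradient samples: }\mathrm{poly}\cdot\epsilon^{-2},\qquad\text{Hessian samples: }\mathrm{poly}\cdot\epsilon^{-1}.
$$

No objective values are sampled. The order $\epsilon^{-2}$ is optimal even with smoothing. Indeed, for $F_0(x;\xi)=\frac12\|x\|^2-\xi^Tx$ with Gaussian $\xi$ and $a$, locating an interior minimizer amounts to estimating a Gaussian mean.

### 3.5 Discussion on computations and limitations

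**Computational cost.** Fixing the signs of the constraint models splits each subproblem into at most $2^{m+r}$ quadratic programs, each with $m+r+2$ quadratic constraints. Bienstock [7] proved the following for any fixed number of quadratic constraints, one of them strictly convex. In time polynomial in the input size and $\log(1/\varepsilon)$, one can either certify infeasibility or find an $\varepsilon$-feasible point whose value exceeds the optimum by at most $\varepsilon$. Since $B(x)$ is convex and contains a ball of radius $\rho/2$, such a point can be moved into $B(x)$ at a polynomial multiple of this error. For fixed $m+r$, every iteration thus takes polynomial time.

**Limitations.** When the number of constraints grows, the subproblems are NP-hard in general. Theorem 1 then bounds iterations, evaluations and samples, but not arithmetic. We have not proved a polynomial time bound in that generality. The next section proves one for a class that is already hard in the worst case. The polynomials in (4) are also far too large to serve as practical parameter choices.

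## 4 Exact Solutions in Polynomial Time

When solutions lie at vertices, local descent can replace the nonconvex subproblems. Let $S$ be a finite set with a known element $x_0$ and a feature map $\psi:S\to\{0,1\}^d$. Each $x\in S$ has a neighborhood $\mathcal N(x)\subseteq S$. The objective is

$$
\phi_a(x)=f_0(\psi(x))-a^T\psi(x),\qquad|f_0|\le\Upsilon,
$$

where $f_0$ is arbitrary. We suppose that neighborhoods can be listed, and $\psi$ and $\phi_a$ evaluated, in polynomial time. We count arithmetic operations on real numbers. A point $x$ is a *strict local minimum* if $\phi_a(y)>\phi_a(x)$ for every $y\in\mathcal N(x)$ with $\psi(y)\ne\psi(x)$.

The routine $\mathrm{Descend}(\eta)$ evaluates the gain of every neighbor with error at most $\eta/4$. If the best estimated gain is at least $\eta/2$, it moves there and repeats. Otherwise it stops. Given a walk $a_0,\dots,a_\tau=a$, we obtain $x_t$ by running $\mathrm{Descend}(\eta)$ on $\phi_{a_t}$ from $x_{t-1}$. The output is $x_\tau$.

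**Theorem 2 (Smoothed polynomial time).** For a suitable walk and $\eta$, the output is a strict local minimum of $\phi_a$ with probability at least $1-\delta$ in each of the following settings.

(a) The tilt satisfies Assumption 1. The time is polynomial in the problem size, $\Upsilon$, $1/\sigma$ and $1/\delta$.

(b) The coordinates of $a$ are independent, with arbitrary densities on $[-1,1]$ bounded by $\varphi$. The algorithm is given $a$ and can sample from these densities. The time is polynomial in the problem size, $\Upsilon$, $\varphi$ and $1/\delta$.

*Proof.* See Appendix C.

With exact evaluations the output can be checked. Repeating with $\delta=1/2,1/4,\dots$ gives an algorithm that never errs and has smoothed polynomial running time in the sense of [4].

**Corollary 1.** In either setting of Theorem 2, the following can be found in polynomial time with probability at least $1-\delta$.

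(a) A strict local minimizer satisfying strict complementarity, for any continuously differentiable $f$ on $[0,1]^d$ that is concave in each coordinate. Sampled values of $f$ with variance at most $\Upsilon^2$ suffice.

(b) A locally maximal cut in any graph with perturbed edge weights, for moves of any fixed number of vertices.

(c) An exact pure Nash equilibrium of any congestion game with listed strategies and perturbed resource costs.

*Proof.* For (a), take $S=\{0,1\}^d$ with single-coordinate flips. By concavity, the derivative of $f$ along an edge leaving the output is at least the increase of $f$ along that edge, which is positive. All $d$ active constraints thus have positive multipliers, and the vertex is a strict local minimizer. Only polynomially many values are requested. By Chebyshev's inequality and a union bound, polynomial batches make all of them accurate to $\eta/8$ with probability $1-\delta/2$. Apply Theorem 2, with $\delta/2$, to the run in which inaccurate estimates are replaced by exact values.

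For (b), let $\psi$ indicate the cut edges, let $a$ be the weights, and put $f_0=0$.

For (c), let $\psi_{e,k}$ indicate that resource $e$ has at least $k$ users, let $-a_{e,k}$ be its cost at load $k$, and put $f_0=0$. Then $\phi_a$ is Rosenthal's potential, whose local minima under unilateral deviations are the pure equilibria. ∎

## 5 Conclusion

After a small random tilt, the global and local phases of stochastic constrained optimization can be joined by a polynomial bound. The limit is a strict local minimizer, the local rate is superlinear, and the sample size has the optimal order in $\epsilon$. For problems with vertex solutions, the same argument gives exact solutions in smoothed polynomial time.

Two questions remain. The first is whether polynomial time is achievable with an unrestricted number of general inequality constraints. The second is whether line-search methods such as that of [22] admit a comparable bound without the auxiliary walk.

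## A Proofs of Section 2

### A.1 Proof of Lemmas 1 and 2

Condition on $(\tau,u_1,u_2,\dots)$. Under $\mathbb P$, the law of $a_0$ is the prescribed law shifted by $-b_0$. Under $\mathbb P^\circ$, it is unshifted. Hence

$$
\mathrm{TV}(\mathbb P,\mathbb P^\circ)\le\mathbb E\|b_0\|/\sigma\le h\sqrt{Td}/\sigma .
$$

For Lemma 2, sum the identity

$$
G_t=\phi_{a_{t-1}}(x_{t-1})-\phi_{a_t}(x_t)-(a_t-a_{t-1})^T\psi(x_{t-1})
$$

over $t$ and take expectations. ∎

### A.2 Proof of Lemma 3

We have

$$
V(u)=\max_{y\in B}\{\phi(x)-\phi(y)+hu^T(y-x)\}\ge0.\tag{8}
$$

Fix $j$ and all coordinates of $u$ except $t=u_j$, and regard $V$ as a function of $t\in\mathbb R$. It is convex with slopes in $[-h\rho,h\rho]$. Its distributional second derivative is therefore a measure $\nu$ of mass at most $2h\rho$.

**(a)** Put $M=2dh\rho/\beta$. Call $t$ *bad* if it belongs to an open interval $I$ with $\nu(I)>M|I|$. Any compact set of bad points is covered by finitely many such intervals. After removing redundant intervals, no point lies in more than two of them. The bad set thus has length at most $4h\rho/M$, and $u_j$ is bad with probability at most $2h\rho/M=\beta/d$.

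If $t$ is not bad, then $V$ is differentiable at $t$ and

$$
V(t+w)\le V(t)+V'(t)w+\tfrac M2w^2\qquad\forall w\in\mathbb R.
$$

Let $y^\star$ be any minimizer. By (8), $V'(t)=h(y^\star_j-x_j)$. For $y\in B$, write $D=\phi^u(y)-\phi^u(y^\star)$. Again by (8),

$$
V(t+w)\ge V(t)-D+wh(y_j-x_j).
$$

Combining the two displays and optimizing over $w$ gives $D\ge h^2(y_j-y_j^\star)^2/(2M)$.

With probability at least $1-\beta$, no coordinate is bad. Averaging over $j$ then gives $D\ge h^2\|y-y^\star\|^2/(2dM)$, which is the claim.

**(b)** Put $\ell=\rho/(2\sqrt d)$. Let $E$ be the closed set of $t\in[-1,1]$ at which some minimizer has $y_j-x_j\ge\ell$. Suppose $E$ is nonempty, and let $t_0=\min E$. By (8), $V(t)\ge h\ell(t-t_0)_+$. Conditionally on the other coordinates, it follows that

$$
\mathbb EV\ge h\ell\Big(\frac{1-t_0}2\Big)^2\ge h\ell\,\mathbb P(E)^2 .
$$

By Jensen's inequality, the unconditional probability of this event is at most $(\mathbb EV/(h\ell))^{1/2}$. The event with $y_j-x_j\le-\ell$ is symmetric. A minimizer farther than $\rho/2$ from $x$ triggers one of these $2d$ events. ∎

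## B Proofs of Section 3

Let $\zeta=\bar\nabla f-\nabla f(x)$ and $Z=\bar\nabla^2f-\nabla^2f(x)$. These errors do not involve the tilt. Since $|\cdot|$ and $(\cdot)_+$ are 1-Lipschitz, Taylor's theorem gives, for $x,y\in\mathcal X$,

$$
\phi_a(y)=f(x)+\mathcal M(y;x)-\zeta^T(y-x)-\tfrac12(y-x)^TZ(y-x)+\mathrm{rem}(y),\tag{9}
$$

where $|\mathrm{rem}(y)|\le L\|y-x\|^3$.

### B.1 Proof of Lemma 4

We work first under $\mathbb P^\circ$. Up to an additive constant, which we drop, the subproblem at time $t$ depends only on $x_{t-1}$, $a_t$ and fresh samples. We may therefore define $x_t$ by Step 2 for all $t\le T$. This process is independent of $\tau$, and $u_t$ is independent of its history up to time $t-1$.

Define the available gain

$$
V_t=\phi_{a_t}(x_{t-1})-\min_{B(x_{t-1})}\phi_{a_t}.
$$

The batch sizes give $\mathbb E^\circ\|\zeta\|\le\Upsilon\rho^2$ and $\mathbb E^\circ\|Z\|\le\Upsilon\rho$. By (9), the largest model error on $B(x_{t-1})$ has mean at most $3L\rho^3$. Counting this error twice and adding the solver tolerance, the realized gain satisfies

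$$
\mathbb E^\circ G_t\ge\mathbb E^\circ V_t-7L\rho^3 .
$$

Next, $\mathbb E^\circ\|a_0\|\le\Upsilon$ and $\mathbb E^\circ\|a_T\|\le\Upsilon+1$. Lemma 2 with $\psi(x)=x$ yields

$$
\sum_{t=1}^T\mathbb E^\circ G_t\le2\Upsilon+\Lambda\Upsilon+\Upsilon(2\Upsilon+1)\le2\Lambda\Upsilon=TKh^2 .
$$

By (5), $7L\rho^3=7L\kappa^2\rho h^2\le h^2\le Kh^2$. Hence

$$
\frac1T\sum_{t=1}^T\mathbb E^\circ V_t\le2Kh^2.\tag{10}
$$

Condition on the history up to time $t-1$, and apply Lemma 3 with $\phi=\phi_{a_{t-1}}$, $B=B(x_{t-1})$, $u=u_t$ and $\beta=\delta/5$. The growth modulus in part (a) equals $\mu$. We average over the history and over $t=\tau$. Quadratic growth fails with probability at most $\delta/5$. By part (b), Jensen's inequality and (10), the probability of a minimizer farther than $\rho/2$ from $x_{\tau-1}$ is at most

$$
2d\,\big(4\sqrt d\,K/\kappa\big)^{1/2}\le\delta/5 .
$$

By Lemma 1, returning to $\mathbb P$ costs another $\delta/5$. By Markov's inequality, $\|a\|\le5\Upsilon/\delta$ except with probability $\delta/5$. Since $a_\tau=a$, with probability at least $1-4\delta/5$ we have this bound on $\|a\|$ and a point $x^\star\in\mathcal X$ satisfying (6) and $\|x^\star-z_0\|\le\rho/2$.

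On this event, $x^\star$ is a local minimizer of $\phi_a$ over $\mathcal X$, and $\|\nabla f(x^\star)\|\le6\Upsilon/\delta<\Lambda/\Upsilon$. If $x^\star$ were infeasible, Assumption 3 would give a direction into $\mathcal X$ along which $\phi_a$ has a negative derivative. Thus $x^\star\in\Omega$. ∎

### B.2 Proof of Theorem 1

We work on the event of Lemma 4. Feasible points within $\rho/2$ of $x^\star$ belong to $B(z_0)$, and $\phi_a=f$ on $\Omega$. So (6) gives part (a).

By Chebyshev's inequality and (3), each of the bounds

$$
\|\zeta\|\le\frac{\mu s_{k+1}}8,\qquad\|Z\|\le\frac{\mu s_{k+1}}{8s_k}\tag{11}
$$

fails at iteration $k$ with probability at most $\delta\epsilon/(30s_{k+1})$. By (7), all of them hold except with probability $\delta/5$.

We prove $\|z_k-x^\star\|\le s_k$ by induction. The case $k=0$ is in Lemma 4. Write $e=\|z_{k+1}-x^\star\|\le2\rho$. Since $x^\star\in B(z_0)$, we have $\mathcal M(z_{k+1};z_k)\le\mathcal M(x^\star;z_k)+Ls_k^3$. Applying (9) at both points and using (6),

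$$
\begin{aligned}
\mu e^2&\le Ls_k^3+L(e+s_k)^3+Ls_k^3+\|\zeta\|e+\tfrac12\|Z\|\,e(e+2s_k)\\
&\le\big(4Le+\tfrac12\|Z\|\big)e^2+6Ls_k^3+\big(\|\zeta\|+\|Z\|s_k\big)e .
\end{aligned}
$$

By (5), $4Le\le\mu/12$. By (11) and $s_{k+1}\le s_k$, we have $\|Z\|/2\le\mu/16$. Also, $6Ls_k^3=\mu s_k^3/(4\omega)\le\mu s_{k+1}^2/4$. Therefore

$$
\tfrac\mu2e^2\le\tfrac\mu4s_{k+1}^2+\tfrac\mu4s_{k+1}e,
$$

which forces $e\le s_{k+1}$.

Finally, (3) gives $s_k=\max\{\epsilon,\ \omega(\rho/\omega)^{(3/2)^k}\}$. Since $\rho/\omega\le1/4$ and $\omega\le1$, part (b) and the iteration count follow. ∎

## C Proof of Theorem 2

Every move of $\mathrm{Descend}(\eta)$ has true gain at least $\eta/4$. If some neighbor of the starting point has gain $b\ge3\eta/4$, a move is made, and its gain is at least $b-\eta/2$. In all cases the total gain is at least $b_+-\eta$, where $b$ is the gain of any neighbor of the starting point.

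Suppose $x_t$ is not a strict local minimum of $\phi_{a_t}$. Choose a neighbor $y$ with $w=\psi(y)-\psi(x_t)\ne0$ and $\phi_{a_t}(y)\le\phi_{a_t}(x_t)$. Under $a_{t+1}$, its gain is at least $(a_{t+1}-a_t)^Tw$. Hence

$$
G_{t+1}\ge\big((a_{t+1}-a_t)^Tw\big)_+-\eta,\qquad w\in\{-1,0,1\}^d\setminus\{0\}.\tag{12}
$$

For the analysis, we continue the process up to time $T+1$. All gains are nonnegative.

**Case (a).** Use the walk (2) with

$$
T=\Big\lceil\Big(\frac{360\,d\,\Upsilon}{\delta^2\sigma}\Big)^2\Big\rceil,\qquad h=\frac{\delta\sigma}{3\sqrt{Td}},\qquad\eta=\frac h8 .
$$

We work under $\mathbb P^\circ$, which costs $\delta/3$ by Lemma 1. Lemma 2 gives

$$
\sum_{t=1}^{T+1}\mathbb E^\circ G_t\le2\Upsilon+\sqrt d\,(2\Upsilon+1)\le R:=5\sqrt d\,\Upsilon .
$$

In (12), pick $j$ with $w_j\neq0$. The other coordinates of the increment are independent and centered. By Jensen's inequality, the positive part has conditional mean at least $h\,\mathbb E(u_{t+1,j})_+=h/4$. Thus $G_{t+1}$ has conditional mean at least $h/8$ whenever $x_t$ is not a strict local minimum. Since $\tau$ is uniform and independent of the process,

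$$
\mathbb P^\circ(x_\tau\text{ is not a strict local minimum of }\phi_{a_\tau})\le\frac{8R}{Th}\le\frac\delta3 .
$$

By Markov's inequality, the total number of moves exceeds $12R/(\eta\delta)$ with probability at most $\delta/3$. Stopping at this budget proves the claim.

**Case (b).** A bounded density can change abruptly under small shifts, so we use a walk that preserves it exactly. Set

$$
M=\Big\lceil\frac{24d}\delta\Big\rceil,\qquad\gamma=\frac{\delta}{8dM^2\varphi},\qquad\eta=\frac\gamma2,\qquad R=2\Upsilon+2d,\qquad T=\Big\lceil\frac{8R}{\gamma\delta}\Big\rceil .
$$

For each $j$, draw $M-1$ independent copies of $a_j$, and sort them together with $a_j$. The probability that two values in some list are closer than $2\gamma$ is at most $d\binom M2\,4\gamma\varphi\le\delta/4$. We condition on sorted lists for which this does not occur. By exchangeability, the ranks of $a_1,\dots,a_d$ in their lists are independent and uniform.

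On each list, consider the chain that moves to an adjacent value at distance $s$ with probability $\gamma/s\le1/2$, and otherwise stays put. Run these chains independently across coordinates. Their transition matrices are symmetric, so they are reversible with respect to the uniform law. Draw $\tau$ uniformly from $\{1,\dots,T\}$, run the chains from $a$ for $\tau$ steps, and reverse the trajectory. The result ends at $a$. It has the law of a stationary trajectory stopped at the independent time $\tau$.

At an interior value of a list, the increment has mean zero and its positive and negative parts each have mean $\gamma$. At the lowest value its mean is $\gamma$, and at the highest it is $-\gamma$. Each end has probability $1/M$. Lemma 2 therefore gives

$$
\sum_{t=1}^{T+1}\mathbb EG_t\le R+\frac{2Td\gamma}M .
$$

Suppose $x_t$ is not a strict local minimum and no coordinate is at an end of its list. Then (12) and Jensen's inequality show that $G_{t+1}$ has conditional mean at least $\gamma-\eta=\gamma/2$. Consequently,

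$$
\mathbb P(x_\tau\text{ is not a strict local minimum of }\phi_a)\le\frac{2d}M+\frac2{\gamma T}\Big(R+\frac{2Td\gamma}M\Big)\le\frac\delta2 .
$$

Including the spacing event, the failure probability is below $\delta$. Each of the at most $T$ calls to $\mathrm{Descend}$ makes at most $4R/\eta$ moves, so the time is polynomial. ∎
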